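\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{pfclaim}{\noindent{\em Proof of the claim. }}{\hfill$\Diamond$\smallskip}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\B{\mathbb B}\def\OO{\mathbb O}
\def\cO{\mathscr O}\def\cY{\mathscr Y}\def\cL{\mathscr L}\def\cG{\mathscr G}
\def\cK{\mathscr K}\def\cV{\mathscr V}\def\cA{\mathscr A}\def\cP{\mathscr P}
\def\cD{\mathscr D}\def\fm{\mathfrak m}\def\fp{\mathfrak p}\def\fX{\mathfrak X}
\def\eps{\varepsilon}\def\Spec{\operatorname{Spec}}\def\Spd{\operatorname{Spd}}
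\def\Div{\mathrm{Div}}\def\AS{\mathrm{AS}}\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}\def\Fr{\mathrm{Fr}}\def\Sw{\operatorname{Sw}}
\def\Ind{\operatorname{Ind}}\def\Sym{\operatorname{Sym}}\def\disc{\operatorname{disc}}
\def\res{\operatorname{res}}\def\sgn{\operatorname{sgn}}\def\pr{\mathrm{pr}}

\begin{document}
\title{Root numbers of isolated singularities in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper determines the local $\eps$-factor of an isolated singularity of odd relative dimension over a $p$-adic ring, with no restriction on wild ramification.

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\pi$ and residue field $k=\F_q$. Let $X$ be a regular flat $\cO$-scheme of finite type and of even dimension $n$, smooth over $\cO$ except at one $k$-rational point. This point carries a Galois representation $\Phi$ (the $\ell$-adic vanishing cycles) and a module $M$ of finite length $\mu$ (the Milnor module). The identity $\dim\Phi+\Sw\Phi=\mu$, conjectured by Deligne in \cite[Exp.XVI]{SGA7}, was proved by Beraldo and Pippi \cite{BP}. It does not determine the sign of the local constant $\eps_0(\Phi)$, which is what enters functional equations and parity conjectures.

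In equal characteristic, Takeuchi \cite{Ta} expressed this sign through a bilinear form on $M$. His proof deforms the singularity into double points, and uses a continuity theorem for $\eps$-factors that rests on Laumon's cohomological formula \cite{La}. Both steps need a ground field, and to our knowledge the case of mixed characteristic has remained open.

Over $\cO$, the residue pairing on $M$ takes values in $K/\cO$, and it still has a discriminant. For odd $p$ we prove (theorem \ref{th_main}) that
$$
(-1)^\mu\,\eps_0(\Phi)=\Bigl(\frac{(-1)^{n\mu/2}\disc M}{k}\Bigr)\cdot q^{n\mu/2}.
$$
For every $p$, including $p=2$, we show that the sign is the signature of Frobenius on an explicit finite set of double points (theorem \ref{th_Morse}).

It follows that the root number of a curve with a reduced regular model, or of a regular projective hypersurface of odd relative dimension, is a product of such local signs and of a term read on the special fibre. Earlier formulas cover tame reduction \cite{Bi1}, elliptic curves \cite{Ro,Ko,DD}, and some special wild families of hyperelliptic curves \cite{Bi2,Me}.

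The plan is that of Takeuchi, but we deform the equation $g(x)=\pi$ into $g(x)=\pi+[z]$, where $[z]$ is a Teichm\"uller element. On the disc of Fargues and Fontaine, where $\pi$ is the variable, this splits the singularity into $\mu$ nodes.

Chapter \ref{ch_harmonic} constructs a Fourier kernel on that disc and proves a determinant formula of Laumon's type for it. Non-archimedean kernels built from the logarithm, and their use in computing determinants by stationary phase, are due to Ramero \cite{Ra}, who works with rigid curves in characteristic zero; a different Fourier transform, on Banach--Colmez spaces, is studied in \cite{AL}. Our computation in rank one adapts Deligne's argument with symmetric powers (see \cite{Gu}), and uses class field theory in the geometric form of Fargues \cite{Fa}.

Chapter \ref{ch_sing} follows the determinant along the deformation. Section \ref{sec_phase} evaluates it at the nodes, section \ref{sec_disc} identifies the result with the discriminant, and section \ref{sec_appl} contains the application to root numbers.

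We do not treat non-isolated singularities, and for $p=2$ we do not reduce our sign to an Arf invariant, as \cite{Ta} does. Nor do we treat even relative dimension, where the cohomology is orthogonal and root numbers are governed by Stiefel--Whitney classes (see \cite{Sa}).

\section{Harmonic analysis on the Witt disc}\label{ch_harmonic}

\subsection{Divisors and their cohomology}
Fix a prime $\ell\neq p$. Let $\OO$ be the ring of integers of a finite extension of the completion of $\Q_\ell^{\rm ur}$, to be enlarged when needed, and let $\Lambda:=\OO/\ell^s$. Cohomology with coefficients in $\OO$ is the derived limit over $s$.

Let $F$ be the completed perfection of $k((c))$, and $C$ its completed algebraic closure. Choose compatible roots $c^r\in C$ for $r\in\Q$. We set $u:=c^b$, where the integer $b>0$ is arbitrary in this chapter.

We work with diamonds over $F$ \cite{Sc2}, with test objects $\mathrm{Spa}(R,R^+)$, and put $W_\cO(R):=W(R)\otimes_{W(k)}\cO$. A {\em point} is a geometric point of rank one. The symbol $R\Gamma$ denotes cohomology over $C$, or over the point under consideration. Sheaves on schemes are pulled back without change of notation; they are then overconvergent.

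\begin{para}\label{par_facts}
We use the following facts on spatial (hence quasi-compact and quasi-separated) diamonds.
\begin{enumerate}
\item[(a)] Direct images commute with base change. Cohomology and \'etale sites commute with cofiltered limits (\cite[Prop.17.6, 14.9, 11.23]{Sc2}).
\item[(b)] The cohomology of an overconvergent sheaf is unchanged by passing to a quasi-compact open subset containing all rank one points, as one checks on the stalks of the direct image. Hence direct images preserve overconvergence, and the K\"unneth formula holds for overconvergent sheaves with flat stalks.
\item[(c)] A {\em ball} $R\mapsto(R^+)^I$, with $I$ countable, is acyclic. So pullback along a map which is locally a product with a ball preserves cohomology.
\end{enumerate}
The additive group $\B:R\mapsto W_\cO(R^+)$ is a ball.
\end{para}

\begin{lemma}\label{lem_cancel}
Let $\cG$ be an overconvergent sheaf on a spatial diamond $Y$, and let $\alpha:\B\times Y\to Y$ be such that $(\pr_\B,\alpha)$ is an automorphism. Suppose that over each point of $Y$ the sheaf $\alpha^*\cG$ is the tensor product of a constant sheaf and a non-trivial multiplicative rank one local system $\cK$ of $p$-power order. Then $R\Gamma(Y,\cG)=0$.
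\end{lemma}
\begin{proof}
By (c) we have $R\Gamma(Y,\cG)=R\Gamma(\B\times Y,\alpha^*\cG)$. By (a) and (b), it suffices to show that $H:=H^*(\B,\cK)$ vanishes, and we may take a field of coefficients. The K\"unneth formula and the substitution $(a,a')\mapsto(a,a+a')$ give $H\otimes H\simeq H$. Since $H^0=0$, inspection of the lowest degree gives $H=0$.
\end{proof}

\begin{para}\label{par_div}
For $d\geq0$ and rational $r>0$, consider the ball
$$
P^d_r:=\pi^d+[u^r]W_\cO(R^+).
$$
The group $P^0_r$ acts freely on it. Put $P^d:=\bigcup_rP^d_r$ and $\Div^d:=\bigcup_rP^d_r/P^0_r$. We recall the following from \cite[Th.2.4.1]{FF} and \cite[\S II.1, \S VI.1]{FS}.

The space $\Div^1$ is the {\em Witt disc} $\cY:=\Spd\cO\times_{\Spd k}\Spd F$, which classifies untilts over $\cO$, and
$$
P^1_r/P^0_r=D_r:=\{|\pi|\leq|u^r|\}.
$$
An element of $P^1$ which vanishes at an untilt $y$ generates its ideal; we call it a {\em normalized equation} of $y$. Multiplication $\cY^d\to\Div^d$ is the quotient by the symmetric group $S_d$. It is proper, and its geometric fibres are the $S_d$-orbits.

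We write $f(y)$ for the value of $f\in W_\cO(R^+)$ at $y$. We denote by $o$ the untilt where $\pi=0$, and by $j$ the inclusion of its complement.
\end{para}

We abbreviate ``universally locally acyclic'' as ULA. By \cite[\S IV.2]{FS}, this property is local on the source, and is stable under cones, retracts, smooth pullbacks, proper direct images and twists by local systems. A ULA complex is overconvergent, and its direct image with proper supports from a quasi-compact open subset is perfect-constructible. An overconvergent perfect-constructible complex is locally constant.

\begin{lemma}\label{lem_ULA}
Let $Z$ be an affinoid perfectoid space over $F$, with a topologically nilpotent function $z$. Let $g\in\cO[x_1,\dots,x_n]$ satisfy $g(0)=0$. Let $\fX^\circ\to\cY\times Z$ be the space of topologically nilpotent solutions of $g(x)=\pi+z^\sharp$. Then $\Lambda$ is ULA on $\fX^\circ$ over $Z$. In particular (take $g=x_1$ and $n=1$), it is ULA on $\cY\times Z$.
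\end{lemma}
\begin{proof}
Let $\nu:\fX^\infty\to\fX^\circ$ be the proper map obtained by extracting all $p$-power roots of the $x_i$. A section of $\fX^\infty$ over $Z$ consists of an untilt and of $x^\flat\in(R^{\circ\circ})^n$, such that $\pi+[z]-g([x^\flat])$ vanishes at the untilt. This element lies in $P^1$, so it determines the untilt. Thus $\fX^\infty$ is an open perfectoid polydisc over $Z$, and $R\nu_*\Lambda$ is ULA.

Now $\nu$ is a limit of pullbacks of finite flat endomorphisms of $\mathbb A^n_\cO$ of $p$-power degree. Their normalized trace maps exhibit $\Lambda$ as a retract of $R\nu_*\Lambda$.
\end{proof}

\begin{lemma}\label{lem_lisse}
Let $\cG$ be ULA on $\cY\times Z$ over $Z$, and put $\partial D_r:=\{|\pi|=|u^r|\}$. Suppose that $R\Gamma(\partial D_r,\cG_z)=0$ for every point $z$ of $Z$. Then the direct image of $\cG$ under $\pr:D_r\times Z\to Z$ is locally constant, with perfect stalks $R\Gamma(D_r,\cG_z)$.
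\end{lemma}
\begin{proof}
The complement $T$ of $\partial D_r\times Z$ in $D_r\times Z$ is closed in $\cY\times Z$, hence proper over $Z$. So the map $R\pr_*R\underline\Gamma_T\cG\to R\pr_*\cG$ factors through $R\pr_!\cG$. It is an isomorphism, by the hypothesis and \ref{par_facts}(a,b). Thus the overconvergent complex $R\pr_*\cG$ is a retract of a perfect-constructible one.
\end{proof}

\subsection{The kernel}
Let $\varphi$ be the Frobenius of $W(R)$. For $y\in W(R)[1/p]$, the solutions of $\varphi(w)-w=y$ modulo integral Witt vectors form a $\Q_p/\Z_p$-torsor, which is additive in $y$. Fix an injective character $\psi_0$ of $\Q_p/\Z_p$. We obtain a rank one local system $\AS(y)$, normalized so that for $y\in W(k)[1/p]$ the geometric Frobenius acts by $\psi_0(\Tr y)$.

Call $y$ {\em negligible} if it lies in $W(R)+W(R^{\circ\circ})[1/p]$. In that case $\AS(y)$ is canonically trivialized by $w=-\sum_{i\geq0}\varphi^i(y)$.

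Let $\tr$ be the trace from $W_\cO(R)[1/p]$ to $W(R)[1/p]$, and $\delta$ the exponent of the different of $K/\Q_p$. Then $\tr$ maps $\pi^{-\delta}W_\cO(R)$ into $W(R)$, whereas $\tr(\pi^{-\delta-1})$ is $p^{-1}$ times a unit. Put $\psi_K:=\psi_0\circ\Tr_{K/\Q_p}$.

\begin{definition}
For $\xi\in P^d$ we set
$$
\lambda(\xi):=[u^{-1}]\cdot\Bigl(1-\frac\varphi p\Bigr)\tr\log(\xi/\pi^d),\qquad
\cL(\xi):=\AS(\lambda(\xi)).
$$
The logarithm is computed in $W_\cO(R^+)[1/p]/[u^2]$, where it is a finite sum. So $\lambda(\xi)$ is defined up to negligible elements, and $\lambda(\xi\xi')=\lambda(\xi)+\lambda(\xi')$.
\end{definition}

\begin{lemma}\label{lem_kernel}
{\rm(i)} $\cL$ descends to $\Div^d$, and it is trivial at $\pi^d$.

{\rm(ii)} For a finite extension $E/K$, the pullback of $\cL$ to the Witt disc of $E$ is the kernel of $E$.

{\rm(iii)} Up to negligible elements, we have
\begin{align*}
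\lambda(\xi+\zeta)-\lambda(\xi)&=[u^{-1}]\tr(\zeta/\xi)&&\text{for $\zeta\in[u^{2/3}]W_\cO(R^+)$,}\\
\lambda(\xi+[u]a)-\lambda(\xi)&=\tr(a/\pi^d)&&\text{for $a\in W_\cO(R^+)$.}
\end{align*}
\end{lemma}
\begin{proof}
(i): Let $w\in P^0_r$, with norm $w'\in1+[u^r]W(R^+)$. Then $w'^p/\varphi(w')=1+py$ with $y\in[u^r]W(R^+)$. The element $(1-\varphi/p)\tr\log w=p^{-1}\log(1+py)$ is integral, so $\lambda(w)$ is negligible.

(ii): If $\xi_E$ is a normalized equation for $E$, then $\pi\cdot\mathrm{Norm}(\xi_E/\pi_E)$ is a normalized equation of its image in $\cY$. It remains to use $\tr\log=\log\mathrm{Norm}$.

(iii): The higher terms of $\log(1+\zeta/\xi)$, as well as its image under $\varphi$, are divisible by $[u^{4/3}]$. For the second formula, note that $1/\xi\equiv\pi^{-d}$ modulo $[u^r]$ when $\xi\in P^d_r$.
\end{proof}

Let $0<\eta<2/3$. Over a point with field $C'$, an {\em $\eta$-domain} is a subset of a disc $D_r$, with $r\leq\eta$, cut out by finitely many inequalities $|f|\leq|u^{r'}|$ or $|f|\geq|u^{r'}|$, where $f\in W_\cO(\cO_{C'})$ and $0<r'\leq\eta$.

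\begin{proposition}\label{prop_vanish}
Let $\Delta\in\cO[[t]]$ be non-zero, and fix a finite Galois covering of $\Spec\cO[[t]][1/\pi\Delta]$. There exists $\eta>0$, independent of $u$, with the following property.

Let $z\in\fm_{C'}$ and $t:=\pi+[z]$. Let $U$ be an $\eta$-domain on which $|\pi\Delta|\geq|u^\eta|$. Let $\cG$ be a bounded complex on $U$, with locally constant cohomology sheaves that are constant on each connected component of the pullback of the covering. Then $R\Gamma(U,\cG\otimes\cL)=0$.
\end{proposition}
\begin{proof}
We may assume that $\cG$ is a sheaf, and replace $U$ by its preimage in $P^1_r$. The inequalities defining $U$ depend only on $\xi$ modulo $[u^{2/3}]$. So $\B$ acts by $\xi\mapsto\xi+[u^{2/3}]a$, and we check the hypothesis of lemma \ref{lem_cancel} at a point $\xi$.

Let $R^{\sharp+}$ be the untilted ring of the orbit. Modulo $(u^{2/3})^\sharp$, it is an algebra over the valuation ring of the untilt $\xi$, compatibly with $t$. So the normalization of $\cO[[t]]$ in the covering has a point in $R^{\sharp+}/(u^{2/3})^\sharp$. Its Jacobian ideal contains a fixed power $(\pi\Delta)^h$, and $\pi\Delta$ divides $(u^\eta)^\sharp$. If $(2h+1)\eta<2/3$, Newton's method (in Elkik's form, \cite[\S5.4]{GR}) yields a point in $R^{\sharp+}$. Hence the covering splits over the orbit, and $\cG$ is constant there.

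Up to a constant, $\cL$ restricts to the multiplicative sheaf $\AS([u^{-1/3}]\tr(a/\xi))$. After multiplying $\xi$ and $a$ by a unit, we have $\xi=\pi-[y]$ with $|y|\geq|u^\eta|$, and $1/\xi=\sum_i[y^i]\pi^{-i-1}$. Assume $\delta\eta\leq1/3$, and restrict to $a=[a_0u^{1/3}y^{-\delta}]$ with $|a_0|\leq1$. All terms with $i\neq\delta$ are negligible. There remains $\AS([a_0]\tr\pi^{-\delta-1})$, a non-trivial Artin--Schreier sheaf on the unit disc.
\end{proof}

\subsection{Local constants as determinants}
Let $\Fr\in\mathrm{Gal}(C/F)$ induce the geometric Frobenius on $\bar k$ and fix all the $c^r$. For a continuous representation $V$ of $G_K$ on a finite free $\OO$-module, put
$$
H(V):=R\Gamma(\cY,j_!V\otimes\cL),\qquad N:=R\Gamma(\cY,\cL).
$$
Ranks and determinants of complexes are alternating.

We use Deligne's constants $\eps_0(V,\psi)$ of \cite[\S5]{De}, for the measure giving $\cO$ volume $1$. They are additive in $V$ and inductive in dimension zero, and
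$$
\eps_0(V,\psi(a\,\cdot))=\det V(a)\,|a|^{-\dim V}\eps_0(V,\psi).
$$
For a character $\chi$ of conductor $a(\chi)$, put $m:=\max(1,a(\chi))$. Then
$$
\eps_0(\chi,\psi_K)=q^\delta\chi(\pi)^{m+\delta}G(\chi),\qquad
G(\chi):=\sum_{a\in(\cO/\pi^m)^\times}\chi^{-1}(a)\psi_K(a/\pi^{m+\delta}).
$$

\begin{theorem}\label{th_det}
The complexes $N$ and $H(V)$ are perfect, of ranks $-\delta$ and $-(\dim V+\Sw V+\delta\dim V)$. Moreover
$$
\det(-\Fr\,|\,H(V))^{-1}=\eps_0(V,\psi_K)\cdot\bigl(q^\delta\det(-\Fr\,|\,N)\bigr)^{-\dim V}.
$$
\end{theorem}
\begin{proof}
Apply proposition \ref{prop_vanish} with $\Delta=1$ to the reduction of $V$ modulo the maximal ideal. By Mayer--Vietoris, $H(V)$ and $N$ are computed on $D_r$ for all small $r$. Then $N$ is perfect by lemmas \ref{lem_ULA} and \ref{lem_lisse}. So is $H(1)$, because of the triangle $H(1)\to N\to\OO$.

Let $E/K$ be finite, of residue degree $f$. Over $C$, the space $\Spd\cO_E\times_{\Spd k}\Spd F$ consists of $f$ Witt discs of $E$, permuted cyclically by $\Fr$. By lemma \ref{lem_kernel}(ii), $H(\Ind V')$ is a sum of $f$ copies of $H_E(V')$, and
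\begin{equation}\label{eq_ind}
\det(-\Fr\,|\,H(\Ind V'))=\det(-\Fr^f\,|\,H_E(V')).
\end{equation}
The reduction of $V$ has a right resolution by sums of representations $\Ind 1$, and $D_r$ has finite cohomological dimension. So $H(V)$ is perfect.

By \eqref{eq_ind} and Brauer induction in dimension zero (\cite[Prop.1.5]{De}), it suffices to prove the theorem for characters $\chi$, over every $p$-adic field. Indeed, the case of characters over $E$ shows that the constant involving $N_E$ cancels in the induced virtual representations of dimension zero. An unramified twist affects both sides in the same way, so we assume $\chi(\pi)=1$.

Let $W_m:=W_\cO/\pi^m$, a perfect ring scheme over $k$. Let $\cK_\chi$ be the Lang sheaf on $W_m^\times$ with trace function $\chi^{-1}$, extended by zero to $W_m$. It is canonically trivial on $1+W_m(R^{\circ\circ})$. Hence
$$
\cG_d(\xi):=\cK_\chi(\xi\bmod\pi^m)\otimes\cL(\xi)
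$$
descends to $\Div^d$.

\begin{claim}\label{cl_sym}
After inverting $\ell$, we have $R\Gamma(\Div^d,\cG_d)=\Sym^dH(\chi)$ and $R\Gamma(\Div^d,\cL)=\Sym^dN$, the symmetric powers being taken in the graded sense.
\end{claim}
\begin{pfclaim}
First we check that $\cG_1=j_!\chi\otimes\cL$. Let $Q(T):=\pi T+T^q$, and let $\varphi_q$ be the $q$-Frobenius. By \cite[\S1.2]{FF}, a generator of the Tate module of the Lubin--Tate group of $Q$ over an untilt gives $y\in W_\cO(R^{\circ\circ})$ with $\varphi_q(y)=Q(y)$, whose value at the untilt is a primitive $\pi$-torsion point. Then $\varphi_q(y)/y=\pi+y^{q-1}$ is a normalized equation, up to a factor in $1+W_\cO(R^{\circ\circ})$. Changing the generator by $a\in\cO^\times$ multiplies $y$ by $a$, up to a factor of the same kind. So the Lang torsor is the Lubin--Tate torsor, as required.

By multiplicativity, $\cG_d$ pulls back $S_d$-equivariantly to $\cG_1^{\boxtimes d}$ on $\cY^d$. By \ref{par_div}, $\cG_d$ is the sheaf of $S_d$-invariants in the direct image of this pullback. Summing over $S_d$ shows that, once $\ell$ is inverted, its cohomology is the invariant part of $R\Gamma(\cY^d,\cG_1^{\boxtimes d})$. The latter is $H(\chi)^{\otimes d}$, by the K\"unneth formula on $D_r^d$. The same argument applies to $\cL$.
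\end{pfclaim}

\begin{claim}\label{cl_Gauss}
(i) $R\Gamma(\Div^{m+\delta+1},\cG_{m+\delta+1})=0$ and $R\Gamma(\Div^{\delta+1},\cL)=0$.

(ii) For $d=m+\delta$, there is an $\Fr$-equivariant isomorphism
$$
R\Gamma(\Div^d,\cG_d)\simeq\mathfrak G\otimes R\Gamma(\Div^\delta,\cL),\qquad
\mathfrak G:=R\Gamma\bigl(W_{m,\bar k},\cK_\chi\otimes\AS(\tr(a/\pi^d))\bigr).
$$
\end{claim}
\begin{pfclaim}
By \ref{par_facts}(c), we may compute on $P^d_r$ with $r\leq2/3$, and then let $r\to0$.

(i): Under $\xi\mapsto\xi+[u]\pi^ma$, the sheaf changes by $\AS(\tr(a/\pi^{\delta+1}))$. So lemma \ref{lem_cancel} applies. For $\cL$, put $m=0$.

(ii): Write $\xi=\tau+\pi^m\xi_1$, with $\tau=\sum_{i<m}[x_i]\pi^i$ and $\xi_1\in P^\delta_r$. Put $\rho:=\max|x_i|$. Consider a shell
$$
|u^\theta|\leq\rho\leq|u^{\theta'}|,\qquad r\leq\theta'\leq\theta<1,\quad\theta-\theta'\leq1/3,
$$
and the map $\alpha(a,\xi):=\xi+[u^{1-\theta}]a\tau$. Modulo $\pi^m$, it multiplies $\xi$ by $1+[u^{1-\theta}]a$. Hence it preserves the shell and the factor $\cK_\chi$, and $(\pr_\B,\alpha)$ is invertible.

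By lemma \ref{lem_kernel}(iii), $\cL$ changes by $\AS([u^{-\theta}]\tr(a\tau/\xi))$. At a given point, let $i$ be the least index with $|x_i|=\rho$, and restrict to $a=[a_0u^\theta/x_i]\pi^{m-1-i}$. We get $\AS([a_0]\tr\pi^{-\delta-1})$, which is non-trivial. So the cohomology of every shell vanishes.

By Mayer--Vietoris, the cohomology of $P^d_r$ is that of $\{\rho\leq|u^\theta|\}$, for all $\theta<1$ close to $1$. Letting $\theta\to1$ and using \ref{par_facts}(a,b), it is that of $\{\rho\leq|u|\}$. On this subset $\tau=[u]a$, with $a$ in the unit polydisc $W_m(R^+)$. By lemma \ref{lem_kernel}(iii), the sheaf is
$$
\cK_\chi([u])\otimes\cK_\chi(a)\otimes\AS(\tr(a/\pi^d))\otimes\cL(\xi_1).
$$
The first factor is constant, and $\Fr$ acts trivially on it, since $\Fr$ fixes $u^{1/(q-1)}$. The next two come from the $k$-scheme $W_m$. Their cohomology on the polydisc is that of their nearby cycles (\cite[Th.3.5.13]{Hu}). This is $\mathfrak G$, since a sheaf over a field is universally locally acyclic (\cite[Th.~finitude, 2.16]{SGA4h}). We conclude by the K\"unneth formula.
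\end{pfclaim}

From now on we invert $\ell$. If $\chi=1$, then $\mathfrak G$ is the trivial line in degree $1$, and $G(1)=-1$. If $\chi\neq1$, every non-unit of $W_m$ is fixed by a connected subgroup of $W_m^\times$ on which $\cK_\chi$ is non-trivial: namely $1+\pi^{m-1}W_m$, or $W_1^\times$ if $m=1$. So $\cK_\chi$ is also the derived direct image of its restriction to $W_m^\times$. Hence $\mathfrak G(m)[2m]$ is dual to the compactly supported cohomology of the dual sheaf on $W_m^\times$. The trace of $\Fr$ on the latter is the conjugate Gauss sum $q^m/G(\chi)$. In all cases $\mathfrak G\neq0$, and if $\mathfrak G$ is a line, the alternating trace of $\Fr$ on it is $G(\chi)$.

By claims \ref{cl_sym} and \ref{cl_Gauss}(i), $H(\chi)$ and $N$ are concentrated in odd degrees, with total dimensions at most $m+\delta$ and $\delta$. By claim \ref{cl_Gauss}(ii), the bound is attained for $H(\chi)$ if and only if it is attained for $N$. Call $K$ {\em good} in that case. The field $\Q_p$ is good, since its $\delta$ is $0$.

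Let $E/K$ be cyclic, and let $\chi$ run over the characters of its Galois group. Then
$$
\sum_\chi\dim H(\chi)=f\dim H_E(1),\qquad\sum_\chi(m_\chi+\delta)=f(1+\delta_E),
$$
the second identity being the conductor-discriminant formula. So $E$ is good if and only if $K$ is. Since local Galois groups are solvable, passing through a Galois closure over $\Q_p$ shows that every $p$-adic field is good.

This gives the ranks. It also shows that the three complexes in claim \ref{cl_Gauss}(ii) are lines. Taking alternating traces of $\Fr$ on them, we find
$$
\det(-\Fr\,|\,H(\chi))^{-1}=G(\chi)\det(-\Fr\,|\,N)^{-1},
$$
which is the stated formula.
\end{proof}

\section{Local analysis of a singularity}\label{ch_sing}

\subsection{Good pencils}
Let $X$ be as in the introduction, with $n$ even, and let $\fm$ be the maximal ideal of $\cO[[x]]:=\cO[[x_1,\dots,x_n]]$. The completed local ring of $X$ at the singular point is $\cO[[x]]/(f)$, with $f\equiv\pi\bmod\fm^2$. We put
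$$
M:=\cO[[x]]/(f,\partial_1f,\dots,\partial_nf),\qquad\mu:=\operatorname{length}M.
$$
The vanishing cycles of $\Z_\ell$ are concentrated in degree $n-1$, where they form a free module $\Phi$ (\cite{Il}). By Artin approximation, $\Phi$ depends only on the completed local ring.

We write $\eps_0(\Phi):=\eps_0(\Phi,\psi)$, where $\psi$ is trivial on $\cO$ but not on $\pi^{-1}\cO$. The choice is immaterial, by lemma \ref{lem_V}(iii) below.

\begin{definition}
A polynomial $g\in\cO[x]\cap\fm^2$ with $g(0)=0$ is {\em good} if:
\begin{enumerate}
\item[(a)] the reduction of its homogenization defines a hypersurface of $\mathbb P^n_k$ which is smooth away from the origin;
\item[(b)] the algebra $B:=\cO[[x]]/(\partial_1g,\dots,\partial_ng)$ is finite and flat over $\cO$;
\item[(c)] the critical points in $B(\bar K)$ are non-degenerate, with pairwise distinct critical values.
\end{enumerate}
\end{definition}

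\begin{lemma}
One may choose $f=\pi-g$ with $g$ good.
\end{lemma}
\begin{proof}
After scaling, $f=\pi-g_0$ with $g_0(0)=0$. Say $\fm^e\subset(f,\partial f)$. By Tougeron's implicit function theorem, a change of $g_0$ by an element of $\fm^{2e+1}$ does not change the singularity.

By Poonen's Bertini theorem with local conditions \cite[Th.1.3]{Po}, there is a form over $k$, of large degree prime to $p$, with the same $2e$-jet as $g_0$ at the origin, whose hypersurface is smooth elsewhere and meets the hyperplane at infinity transversally. Lift it to a polynomial $g$ with the same $2e$-jet as $g_0$. The partial derivatives of the leading form have no common projective zero modulo $\pi$, whence (b). Adding $\pi^{2e+1}$ times a generic linear form ensures (c).
\end{proof}

\begin{para}
Fix a good $g$. Let $v,J\in B$ be the classes of $g$ and of its Hessian determinant. Put
$$
h:=(-1)^{n/2}J,\qquad\Delta(t):=\mathrm{Norm}_{B/\cO}(t-v).
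$$
Then $\Delta$ is separable, and congruent modulo $\pi$ to a power of $t$. Since $M=B/(\pi-v)$, we have $\Delta(\pi)=w_0\pi^\mu$ with $w_0\in\cO^\times$. Let $\chi_h$ be the Kummer sheaf of $\sqrt h$ on $\Spec B_K$.

Let $S:=\Spec\cO[[t]]$, and let $\fX\to S$ be the projective closure of $\{g=t\}$. By (a), its non-smooth locus is $\Spec B$. Let $\cK$ be the derived direct image of $\Lambda$ on $S$. Its restriction to the closed point extends to an unramified complex $\cK_0$, which maps to $\cK$. We set
$$
\cV:=\mathrm{Cone}(\cK_0\to\cK)[n-1].
$$
\end{para}

\begin{lemma}\label{lem_V}
{\rm(i)} $\cV$ is a local system away from $\{\Delta=0\}$, and its restriction to $\{t=\pi\}$ is $j_!(\Phi\otimes\Lambda)$.

{\rm(ii)} On a suitable \'etale neighborhood of $\Spec B_K\subset S$, which is a $B_K$-scheme, there is a triangle
$$
\cV_0\to\cV\to i_!\,\chi_h(-n/2).
$$
Here $\cV_0$ comes from $\Spec B_K$, and $i$ is the inclusion of $\{\Delta\neq0\}$.

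{\rm(iii)} $\det\cV$ extends to a local system on $S$. In particular, $\det\Phi$ is unramified.
\end{lemma}
\begin{proof}
(i) follows from smooth and proper base change.

(ii): The fibre over a root of $\Delta$ has a single node. As $n$ is even, its vanishing cycles form the line $\chi_h(-n/2)$, with trivial inertia action (\cite[Exp.XV]{SGA7}). This gives the triangle over the henselization, and it spreads out.

(iii): By (ii), $\det\cV$ is unramified along $\{\Delta=0\}$. We conclude by purity.
\end{proof}

\subsection{Stationary phase}\label{sec_phase}
Let $\Sigma$ be the set of untilts $y$ of $C$ at which $\Delta(\pi+[c])$ vanishes. Over such an untilt, the hypersurface $g=\pi+c^\sharp$ has a node $P_y$, which is a point of $B$. Let $\tilde\Sigma$ be the set of pairs consisting of $y\in\Sigma$ and a square root of $h(P_y)$; such a root selects a ruling of the tangent cone.

The group $G_F=G_{k((c))}$ permutes both sets. We define the quadratic character
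$$
\kappa:=\sgn_\Sigma\cdot\sgn_{\tilde\Sigma}.
$$

\begin{lemma}\label{lem_simple}
{\rm(i)} For $y\in\Sigma$, lift $P_y$ to a critical point $P$ of $g$ over the completed local ring $B^+_{\rm dR}$ of $y$. Then $\pi+[c]-g(P)$ is congruent to a normalized equation of $y$, modulo the square of the maximal ideal.

{\rm(ii)} The zeros of $\Delta(\pi+[c])$ are simple, different from $o$, and $\mu$ in number.
\end{lemma}
\begin{proof}
Choose $P^\flat\in\fm_C^n$ with $(P^\flat)^\sharp=P_y$. Since $P$ is critical and $[P^\flat]\equiv P$ to first order, we have $g([P^\flat])\equiv g(P)$ to second order. The element $\pi+[c]-g([P^\flat])$ lies in $P^1$ and vanishes at $y$, whence (i).

The zeros are therefore simple, because $\Delta$ is separable. Finally, $w_0^{-1}\Delta(\pi+[c])$ lies in $P^\mu$ and is non-zero modulo $\pi$.
\end{proof}

\begin{theorem}\label{th_Morse}
For every $p$, the character $\kappa$ is unramified, and
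$$
(-1)^\mu\,\eps_0(\Phi)=\kappa(\Fr)\cdot q^{n\mu/2}.
$$
\end{theorem}
\begin{proof}
We prove the identity in $\Lambda=\OO/\ell^s$, for every $s\geq2$. The exponent $b$ in $u=c^b$ will be taken large, depending on $s$.

Let $Z:=\{|z|\leq|c|\}$ be the perfectoid disc over $F$, and $Z^\circ:=\{|z|=|c|\}$. Let $\cA$ be the pullback of $\cV$ to $\cY\times Z$ under $t=\pi+[z]$.

The pullback of $\fX$ is proper over $\cY\times Z$. It is the union of $\fX^\circ$ and of an open subset which is smooth over $\cY\times Z$. So $\cA$ is ULA over $Z$, by lemma \ref{lem_ULA}.

Put $\xi_z:=w_0^{-1}\Delta(\pi+[z])\in P^\mu$, and $D:=\{|\pi|\leq|c^{1/2\mu}|\}$. On $\partial D$ and outside $D$ we have $|\Delta|=|\pi|^\mu$. So, for large $b$, proposition \ref{prop_vanish} and lemma \ref{lem_lisse} show that
$$
\cP:=R\pr_*(D\times Z,\cA\otimes\cL)
$$
is locally constant with perfect stalks, and that its stalk at $z=0$ is $H(\Phi)\otimes\Lambda$.

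Lemma \ref{lem_simple} holds with $c$ replaced by any value of $z$ on $Z^\circ$. Since $\cY^\mu\to\Div^\mu$ is an $S_\mu$-torsor away from the diagonals, the zero locus $\Sigma_z$ of $\xi_z$ is finite \'etale of degree $\mu$ over $Z^\circ$. It is the pullback of $\Sigma$ under $Z^\circ\to\Spd k((z))$. Let $\bar\Phi$ be the restriction of $\cA$ to $o\times Z^\circ$, which is a local system.

\begin{claim}\label{cl_phase}
For large $b$, we have on $Z^\circ$
$$
\cP\simeq(\bar\Phi\otimes N)\ \oplus\ (\Sigma_z\to Z^\circ)_*(\chi_h\otimes\cL)(-n/2)[-1].
$$
\end{claim}
\begin{pfclaim}
As $e\to\infty$, the subsets $U_o:=\{|\pi|\leq|c^e|\}$ and $U_\Sigma:=\{|\Delta|\leq|c^e|\}$ of $D\times Z^\circ$ decrease to $o\times Z^\circ$ and to $\Sigma_z$. By \ref{par_facts}(a), we can fix $e$ so that they are disjoint, $\cA$ is the pullback of $\bar\Phi$ on $U_o$, and $U_\Sigma$ maps to the \'etale neighborhood of lemma \ref{lem_V}(ii). These conditions do not involve $b$.

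Now take $b$ so large that $|c^{2e}|\geq|u^\eta|$, for the finitely many constants $\eta$ of proposition \ref{prop_vanish} used below. All vanishings are checked at the points of $Z^\circ$.

The direct image of $\cA\otimes\cL$ vanishes on $\{|\pi|\geq|c^e|,\ |\Delta|\geq|c^e|\}$, and on the intersections of this set with $U_o$ and $U_\Sigma$. So $\cP$ is the sum of the contributions of $U_o$ and $U_\Sigma$.

The first is $\bar\Phi\otimes R\Gamma(U_o,\cL)$. This equals $\bar\Phi\otimes N$, by the same proposition applied to the constant sheaf.

On $U_\Sigma$ we have $|\pi|\geq|c^e|$. The complexes $\cV_0$ and $\chi_h(-n/2)$ are trivialized by a finite extension of $K$. So the proposition, with $\Delta=1$, shows that their twists by $\cL$ have zero direct image from $U_\Sigma$. The triangle of lemma \ref{lem_V}(ii), followed by the triangle for $i_!$, then leaves the restriction of $\chi_h(-n/2)\otimes\cL$ to $\Sigma_z$, shifted by $-1$.
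\end{pfclaim}

Put $d:=\dim\Phi$. Comparing the ranks of $\cP$ at $0$ and on $Z^\circ$, by means of theorem \ref{th_det}, we recover $d+\Sw\Phi=\mu$.

The determinant of $(\Sigma_z\to Z^\circ)_*(\chi_h\otimes\cL)$ is $\kappa\otimes\cL(\xi_z)$, by the multiplicativity of $\cL$. Moreover $\det\bar\Phi$ is the unramified character $\det\Phi$, by lemma \ref{lem_V}(iii). So claim \ref{cl_phase} says that the local system
$$
\cD:=(\det\cP)^{-1}\otimes(\det\Phi)^{-\delta}\otimes(\det N)^{d}\otimes\cL(\xi_z)^{-1}\otimes\Lambda(n\mu/2),
$$
which is defined on the whole of $Z$, restricts to $\kappa$ on $Z^\circ$.

\begin{claim}
$\cD$ is geometrically constant, and $\kappa$ is unramified.
\end{claim}
\begin{pfclaim}
As a character of $G_{k((z))}$, $\kappa$ is given by an equation $y^2=\gamma z^i$ with $\gamma\in k^\times$ if $p$ is odd. If $p=2$, it is given by $y^2+y=\gamma(1/z)$, where the polynomial $\gamma$ is constant or of odd degree. These equations extend $\kappa$ to $\{|z|\geq|c|\}$, tamely at infinity.

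Gluing with $\cD$, we get a finite covering of the analytic projective line over $C$, ramified only at infinity and tamely there. It is algebraic, hence trivial. So $\cD$ is geometrically constant, and $\kappa$ is geometrically trivial on $Z^\circ$. The latter forces $i$ to be even, respectively $\gamma$ to be constant.
\end{pfclaim}

Thus $\Fr$ acts by the same scalar on the stalks of $\cD$ at $z=c$ and $z=0$. At $z=c$, the scalar is $\kappa(\Fr)$. At $z=0$, the factor $\cL(\xi_0)=\cL(\pi^\mu)$ is trivial, and theorem \ref{th_det} gives the value
$$
(-1)^\mu\,\eps_0(\Phi,\psi_K)\,q^{-\delta d}\det\Phi(\pi)^{-\delta}q^{-n\mu/2}
=(-1)^\mu\,\eps_0(\Phi)\,q^{-n\mu/2}.\qedhere
$$
\end{proof}

\subsection{The discriminant}\label{sec_disc}
In this section $p$ is odd. The Grothendieck residue defines a perfect symmetric pairing
$$
M\times M\to K/\cO,\qquad
\langle a,a'\rangle:=\mathrm{Res}\begin{bmatrix}aa'\,dx_1\cdots dx_n\\ \partial_1f,\dots,\partial_nf,f\end{bmatrix}.
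$$
We normalize its sign as follows. For $f=\pi-g$ with $g$ good, the Scheja--Storch functional $\res(a):=\Tr_{B_K/K}(a/J)$ defines a perfect pairing $\res(aa')$ on $B$ with values in $\cO$ (\cite{SS}), and
$$
\langle a,a'\rangle=\res\bigl(aa'/(\pi-v)\bigr).
$$
A change of coordinates multiplies the pairing by the square of a unit. A change of $f$, subject to $f\equiv\pi\bmod\fm^2$, multiplies it by an element of $1+\fm$, which is again a square. So its isometry class depends only on the singularity and on $\pi$.

\begin{definition}
Write $M$ as an orthogonal sum of modules $\cO/\pi^{e_i}$, with pairings $a_ixy/\pi^{e_i}$, where $a_i\in\cO^\times$. We set
$$
\disc M:=\prod_i(-1)^{e_i(e_i-1)/2}\,\bar a_i^{\,e_i}\ \in\ k^\times/k^{\times2}.
$$
This is $(-1)^{\mu(\mu-1)/2}$ times the signed discriminant of the class of $M$ in the Witt group of $k$. So it does not depend on the decomposition.
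\end{definition}

\begin{theorem}\label{th_main}
If $p$ is odd, then
$$
(-1)^\mu\,\eps_0(\Phi)=\Bigl(\frac{(-1)^{n\mu/2}\disc M}{k}\Bigr)\cdot q^{n\mu/2}.
$$
\end{theorem}
\begin{proof}
We compute the character $\kappa$ of theorem \ref{th_Morse}. Put $\Gamma:=C^\times/(1+\fm_C)$. For each untilt $y$ of $C$, the map $\sharp$ identifies $\Gamma$ with the corresponding quotient for $y$, so non-zero values $f(y)$ may be read in $\Gamma$. Every element of $\Gamma$ has exactly two square roots. Hence every $G_F$-invariant element defines a quadratic Kummer character, and we write $\sim$ for equality of these characters.

Let $\partial_y$ be the tame symbol at $y$, with values in $\Gamma$, and let $\partial_K$ be the tame symbol of $K$. We denote by $\xi_y$ any normalized equation of $y$. For $f\in\cO^\times P^e$, let $\bar f\in\cO$ be its class modulo $W_\cO(\fm_C)$.

\begin{claim}\label{cl_recip}
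(i) For $y\neq y'$, we have $\xi_y(y')=-\xi_{y'}(y)$ in $\Gamma$.

(ii) If $f\in\cO^\times P^e$ and $f'\in\cO^\times P^{e'}$ are non-zero modulo $\pi$, then $\prod_y\partial_y(f,f')=\partial_K(\bar f,\bar f')$.
\end{claim}
\begin{pfclaim}
(i): Choose $\beta\in\fm_C$ with $\beta^\sharp=\xi_y(y')$. Then $\xi_y=[\beta]+w\xi_{y'}$ for some $w$. Reducing modulo $[u^r]$, for small $r$, shows that $w\in P^0$. Now evaluate at $y$.

(ii): Both sides are bimultiplicative. So we may assume that each of $f,f'$ is a normalized equation or lies in $\cO^\times P^0$. The case of two distinct untilts is (i). The others follow from the definitions, since elements of $P^0$ have value $1$ in $\Gamma$.
\end{pfclaim}

Order $\Sigma$. By (i), $G_F$ acts on $\prod_{y<y'}\xi_y(y')$ through $\sgn_\Sigma$. Also, $\sgn_{\tilde\Sigma}$ is the Kummer character of $\prod_yh(P_y)$. Therefore $\kappa$ is the Kummer character of
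\begin{equation}\label{eq_kappa}
(-1)^{n\mu/2+\mu(\mu-1)/2}\,\Pi,\qquad\Pi:=\prod_{y\neq y'\in\Sigma}\xi_{y'}(y)\cdot\prod_{y\in\Sigma}J(P_y).
\end{equation}

Let $T(t)$ be the symmetric form $\res((t-v)aa')$ on $B\otimes\cO[t]$. Its determinant is $d_0\Delta(t)$, with $d_0\in\cO^\times$. So it is unimodular over the semilocalization of $\cO[t]$ at the primes $(\pi)$ and $(t-\pi)$. Hence it has a diagonalization $\langle\alpha_1,\alpha_2,\dots\rangle$ by polynomials $\alpha_i\in\cO[t]$ prime to $\pi(t-\pi)$.

For a discrete valuation $\nu$, put $\partial_\nu T:=\prod_{i<i'}\partial_\nu(\alpha_i,\alpha_{i'})$. This is the residue of the Hasse invariant, so modulo squares it is independent of the diagonalization. Applying claim \ref{cl_recip}(ii) to the elements $\alpha_i(\pi+[c])$, we get
\begin{equation}\label{eq_recip}
\prod_y\partial_yT(\pi+[c])=\partial_KT(\pi).
\end{equation}

Group the untilts $y$ according to the prime $\fp$ of $K[t]$ lying under them. If $\fp$ does not divide $\Delta$, then $\partial_\fp T$ is a square in the residue field of $\fp$. So these $y$ contribute the square of an invariant element.

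If $\fp$ corresponds to a critical value $v$, then near $\fp$ the form $T$ is the orthogonal sum of $\langle(t-v)/J\rangle$ and a unimodular form. Hence $\partial_\fp T=d_0\Delta'(v)J$ modulo squares. The untilts above such primes are the elements of $\Sigma$, and they are unramified over $\fp$.

Now $\Delta(\pi+[c])=w_0\prod_{y\in\Sigma}\xi_y$ up to a factor in $P^0$, and $(t-v)/\xi_y$ has value $1$ at $y$, by lemma \ref{lem_simple}(i). So the value of $\Delta'(v)$ at $y$ is $w_0\prod_{y'\neq y}\xi_{y'}(y)$. Thus \eqref{eq_recip} becomes
$$
\Pi\sim(d_0w_0)^\mu\,\partial_KT(\pi).
$$

Finally, diagonalize $T(\pi)$ over $\cO$ as $\langle a_i\pi^{e_i}\rangle$, with $a_i\in\cO^\times$ and $e_i\geq0$. Its cokernel, with the inverse form, is $M$. Moreover $\sum e_i=\mu$ and $\prod a_i\sim d_0w_0$. We have
$$
\partial_KT(\pi)\sim(-1)^{\sum_{i<i'}e_ie_{i'}}\prod_ia_i^{\mu-e_i},\qquad
\binom\mu2=\sum_i\binom{e_i}2+\sum_{i<i'}e_ie_{i'}.
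$$
It follows that $(-1)^{\mu(\mu-1)/2}\Pi\sim\disc M$. In view of \eqref{eq_kappa}, this proves the theorem.
\end{proof}

\subsection{Application: root numbers of curves and hypersurfaces}\label{sec_appl}
Let $p$ be arbitrary. Let $X$ be a regular, proper and flat $\cO$-scheme of even dimension $n$, whose special fibre has finitely many singular points.

For such a point $x$, extend scalars to the unramified extension of $K$ with residue field $k(x)$, so that $x$ becomes rational. Let $\mu_x$, $M_x$, $\kappa_x$ be the resulting invariants, and put
$$
w_x:=(-1)^{\mu_x}\kappa_x(\Fr).
$$
For odd $p$, theorem \ref{th_main} gives
$$
w_x=(-1)^{\mu_x}\Bigl(\frac{(-1)^{n\mu_x/2}\disc M_x}{k(x)}\Bigr).
$$
Put $V:=H^{n-1}(X_{\bar K},\Q_\ell)$, and let $R$ be the kernel of $H^n(X_{\bar k},\Q_\ell)\to H^n(X_{\bar K},\Q_\ell)$. The $\eps$-factor of the Weil--Deligne representation of $V$ is $\eps(V)=\eps_0(V)\det(-\Fr\,|\,V^I)^{-1}$, where $I$ is the inertia group.

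\begin{corollary}
{\rm(i)} If $H^{n-1}(X_{\bar k},\Q_\ell)\to V^I$ is surjective, then
$$
\eps(V)=\det(-\Fr\,|\,R)^{-1}\prod_xw_x\,|k(x)|^{n\mu_x/2}.
$$

{\rm(ii)} The hypotheses of {\rm(i)} hold for every regular flat hypersurface $X\subset\mathbb P^n_\cO$.

{\rm(iii)} Let $X$ be a regular proper model of a geometrically connected curve, whose special fibre is reduced and has $e$ irreducible components over $k$. Then the local root number of the Jacobian is $(-1)^{e-1}\prod_xw_x$.
\end{corollary}
\begin{proof}
(i): The vanishing cycle sequence reads
$$
0\to V^I\to V\to\bigoplus_x\Ind\Phi_x\to R\to0.
$$
With our normalizations, $\eps_0$ is invariant under unramified induction, and equals $\det(-\Fr)$ on unramified representations. It remains to apply theorem \ref{th_Morse}.

(ii): Let $G$ be an equation of $X$, and let $\tilde a$ be the Teichm\"uller lift of the coordinates of a singular point of $X_{\bar k}$. By regularity, $G(\tilde a)$ is $\pi$ times a unit. So the form $(G(x^q)-G(x)^q)/\pi$ does not vanish at that point. The singular locus therefore misses a hypersurface, hence it is finite.

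By the weight-monodromy theorem for hypersurfaces \cite[Th.9.6]{Sc1}, $V^I$ has weights $\leq n-1$. Over the maximal unramified extension, the obstruction to lifting a class of $V^I$ to $X$ lies in the $n$-th cohomology with supports in $X_{\bar k}$. By absolute purity, this group is dual to $H^n(X_{\bar k},\Q_\ell)(n)$, so it has weights $\geq n$. The surjectivity follows.

(iii): For curves the surjectivity in (i) is classical. Moreover $R(1)$ is the permutation representation on the geometric components, minus the trivial representation. So $\det(-\Fr\,|\,R)$ has sign $(-1)^{e-1}$.
\end{proof}

\begin{example}
Take the elliptic curve $y^2=x^3+\pi$, with $p$ odd. The module $M$ is generated by $1,x,x^2$. The transformation law for residues gives
$$
\langle1,x\rangle=-\frac1{6\pi},\qquad\langle x^2,x^2\rangle=\frac16,
$$
and the other products of generators vanish. For $p\geq5$ we get $\mu=2$ and $\disc M=-1$, so the root number is $\bigl(\frac{-1}k\bigr)$.

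For $K=\Q_3$ and $\pi=\pm3$, the reduction is wild. We get $\mu=5$ and $\disc M=\pi/6\equiv\mp1$, so the root number is $\mp1$. These are the known values (\cite{Ro,Ko}).
\end{example}

\end{document}
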